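\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fh}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Lh}{\mathcal{L}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\Uh}{\mathcal{U}}
\newcommand{\eg}{\mathfrak{g}}
\newcommand{\oH}{\bar{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inn}{\mathrm{int}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{punkt}[theorem]{$\!\!$}
\newenvironment{remarknn}{\noindent{\bf Remark}\ }{\par\medskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1}\ }{\mbox{}\hfill$\Box$\par\medskip}
\newenvironment{proof}{\noindent{\bf Proof}\ }{\mbox{}\hfill$\Box$\par\medskip}

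\begin{document}
\begin{center}
{\Large\bf Analyticity and finiteness theorems for\\[0.1cm] Anosov systems with smooth foliations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The Lefschetz trace formulas which Guillemin \cite{G} and Patterson \cite{P} proposed for Anosov systems are written in terms of differential forms along the leaves of an invariant foliation. To have a complex of smooth forms one assumes that the foliation is smooth. Deitmar and Deninger \cite{DD} computed the reduced cohomology of this complex for hyperbolic automorphisms of nilmanifolds. They conjectured that it is finite dimensional for every Anosov diffeomorphism with smooth stable and unstable foliations.

Behind this conjecture lies an older question: how rigid is an Anosov system with smooth foliations? Ghys answered it for flows in dimension three \cite{Gh1}, and he showed that a smooth weak stable foliation in that dimension is transversely projective \cite{Gh2}. Benoist, Foulon and Labourie classified the contact flows with smooth splitting \cite{BFL}. Benoist and Labourie proved that a diffeomorphism with smooth splitting which preserves a connection, for example a symplectic one, is algebraic \cite{BL}. For recent work in codimension one see \cite{Gu}.

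All of these results use low codimension or an invariant geometric structure. The general result known to us without such a hypothesis is Hasselblatt's theorem \cite{Ha} that a sufficiently differentiable splitting is $C^\infty$. Real analyticity of the foliations, which Ruelle \cite{R} assumed in his work on zeta functions, looks like a much stronger condition.

In this note we show that it is not stronger. Our first main result is theorem \ref{t33}:
\begin{quote}\it
Let a $C^\infty$ Anosov diffeomorphism or flow on a closed manifold have $C^\infty$ stable and unstable bundles. Then the manifold carries a unique compatible real analytic structure in which the dynamics and both bundles are analytic.
\end{quote}
The second is theorem \ref{t41}:
\begin{quote}\it
Anosov diffeomorphisms with smooth foliations locally depend on finitely many real parameters, up to smooth conjugacy. The same holds for Anosov flows with smooth weak foliations, up to smooth orbit equivalence.
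\end{quote}
There is no assumption on the manifold, the dimensions or the rates of expansion. We do not assume transitivity or an invariant volume, form or connection. Both results come from statements about a single smooth foliation, which also apply to center-unstable foliations of partially hyperbolic maps. For comparison, recall that arbitrary Anosov diffeomorphisms have infinitely many independent smooth invariants, namely the multipliers of their periodic orbits.

We then turn to leafwise cohomology. It is finite dimensional for every smooth weak unstable foliation of an Anosov flow (corollary \ref{t52}). On nilmanifolds we prove a converse to the computation of \cite{DD}: the eigenvalues on first leafwise cohomology decide whether an Anosov diffeomorphism with smooth foliations is smoothly conjugate to an algebraic one (theorem \ref{t61}). It follows that such conjugates fill out entire connected components of the space of these diffeomorphisms. On those components the conjecture of \cite{DD} holds. We do not settle that conjecture for all Anosov diffeomorphisms, and we do not prove that all systems considered here are algebraic.

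The main idea is the following. Finitely many short holonomy maps generate all others. An iterate of the dynamics stretches a short leafwise path into a long one, so each generator $h$ satisfies an equation
\begin{equation}\label{eq:1}
h = F^{-1}\circ h_m\circ\dots\circ h_1\circ F'
\end{equation}
with generators $h_1,\dots,h_m$ and contractions $F,F'$. By Sternberg's theorem \cite{St} the contractions become polynomial in suitable coordinates. On the right of (\ref{eq:1}) the $k$-th derivatives of the generators are damped by a factor $4^{-k}$, while $m$ does not depend on $k$.

Damping of high derivatives is also the mechanism in \cite{Ha} and in de la Llave's regularity theory \cite{Ll}, where the dynamics is analytic from the start. Here the analytic structure has to be found. We read (\ref{eq:1}) as a fixed point equation for a renormalization operator. That renormalization improves regularity is familiar from one-dimensional dynamics, see \cite{Su}. Section 5 uses standard transfer operator methods; for their relation to leafwise cohomology compare Tsujii \cite{T}.

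\section{Background on contracting foliations}

Smooth means $C^\infty$. Let $X$ be a closed connected Riemannian manifold, $f$ a smooth diffeomorphism of $X$, and $\Fh$ a smooth $f$-invariant foliation of codimension $q\ge1$.

\begin{defn}\label{t21}
The pair $(f,\Fh)$ is called contracting if $T\Fh$ has a continuous invariant complement $E^s$ such that for some $n\ge1$
\[
|Tf^n v|<\min(1,|Tf^n w|)
\]
for all $x\in X$ and all unit vectors $v\in E^s_x$, $w\in T_x\Fh$.
\end{defn}

Examples are an Anosov diffeomorphism with a smooth unstable foliation $\Fh^u$, and the time one map of an Anosov flow with a smooth weak unstable foliation $\Fh^{cu}$. For the stable and weak stable foliations one reverses time.

Let $(f,\Fh)$ be contracting. The stable manifold theorem \cite{HPS} gives a smooth closed disc $W(x)$ through each point $x$, everywhere tangent to $E^s$. In exponential coordinates it is a graph over a ball of fixed radius in $E^s_x$, and it depends continuously on $x$ in the $C^1$ topology. The derivative of $f^n$ along these discs tends to zero uniformly.

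Sliding along plaques defines a smooth submersion $p_x$ from a ball of fixed radius about $x$ into $W(x)$. These maps have uniformly bounded derivatives and depend continuously on $x$. They satisfy $p_{x'}(p_x(y))=p_{x'}(y)$ when $x,x',y$ are close.

Fix a small $\varepsilon>0$ and finitely many points $x_i$ such that the balls $V_i^0$ of radius $\varepsilon/2$ about them cover $X$. Let $V_i$ be the ball of radius $\varepsilon$ about $x_i$. Write $p_i=p_{x_i}$ and $W_i=W(x_i)$, and identify $W_i$ with a Euclidean ball in $\R^q$ by its graph parametrization. Choose concentric closed balls $D_i,D_i^+\subset W_i$ of radius $O(\varepsilon)$ with
\[
p_i(\overline{V_i})\subset\inn D_i\;,\qquad D_i\subset\inn D_i^+\;.
\]
Call $i$ and $j$ adjacent if $V_i\cap V_j\ne\emptyset$. In that case put
\[
h_{ij}=p_j|_{D_i^+}:D_i^+\longrightarrow\inn W_j\;,
\]
so that $p_j=h_{ij}\circ p_i$ on $V_i\cap V_j$.

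For large $n$ put $g=f^n$. Choose $\sigma(i)$ with $g(x_i)\in V^0_{\sigma(i)}$, and set
\[
F_i=p_{\sigma(i)}\circ g|_{W_i}\;.
\]

\begin{lemma}\label{t22}
If $n$ is large enough, each $F_i$ embeds $W_i$ in $\inn D_{\sigma(i)}$, with $\|DF_i\|\le1/4$. Moreover, for adjacent $i,j$ there is a chain $i_0=\sigma(i),i_1,\dots,i_m=\sigma(j)$ of successively adjacent indices such that
\begin{equation}\label{eq:2}
F_j\circ h_{ij}=h_{i_{m-1}i_m}\circ\dots\circ h_{i_0i_1}\circ F_i\qquad\text{on }D_i^+\;.
\end{equation}
For $0\le l\le m$ the partial composition $G_l=h_{i_{l-1}i_l}\circ\dots\circ h_{i_0i_1}\circ F_i$ maps $D_i^+$ into $\inn D_{i_l}$ and satisfies $\|DG_l\|\le1/4$.
\end{lemma}

\begin{proof}
Take $n$ so large that every $g(W(x))$ is a piece of $W(gx)$ of diameter less than $\varepsilon/4$. Such a piece meets a plaque at most once. Hence $F_i$ is an embedding into $\inn D_{\sigma(i)}$.

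Join $x_i$ to $x_j$ by a shortest path $x(t)$, $0\le t\le1$, and put $k_t=p_{x(t)}|_{D_i^+}$. Then $k_0$ is the inclusion and $k_1=h_{ij}$. For fixed $y$ the path $t\mapsto k_t(y)$ stays in the plaque of $y$. Choose $0=t_0\le\dots\le t_{m+1}=1$ and indices $i_0=\sigma(i),\dots,i_m=\sigma(j)$ such that $g(x(t))\in V^0_{i_l}$ for $t_l\le t\le t_{l+1}$. For these $t$ we have $gk_t(D_i^+)\subset V_{i_l}$. The map
\[
G_l=p_{i_l}\circ g\circ k_t
\]
does not depend on $t\in[t_l,t_{l+1}]$, since $p_{i_l}$ is constant along leafwise paths. Taking $t=t_l$ gives $G_l=h_{i_{l-1}i_l}\circ G_{l-1}$. Also $G_0=F_i$ and $G_m=F_j\circ h_{ij}$. This proves (\ref{eq:2}).

The derivatives of $p_{i_l}$ and $k_t$ are bounded independently of $n$, and $k_t$ takes values in $W(x(t))$. Hence $\|DG_l\|\le1/4$ for large $n$. The same argument applies to $F_i$.
\end{proof}

Note that $m$ depends on $n$, whereas the bound $1/4$ does not depend on $m$. We now fix $n$.

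\begin{punkt}\label{t23}\rm
Let $x\in\overline{V_i^0}$ and $g(x)\in\overline{V^0_j}$. Join $p_i(x)$ to $x$ in a plaque and cover the image of this path under $g$ by a chain of sets $V_l$. This gives, near $x$,
\begin{equation}\label{eq:3}
p_j\circ g=w\circ F_i\circ p_i\;,
\end{equation}
where $w$ is a composition of transition maps.

Now let $(f',\Fh')$ be close to $(f,\Fh)$, in the $C^\infty$ topology on the map and on the tangent bundle of the foliation. We keep the discs $W(x)$ of $f$ and define $p_i',h_{ij}',F_i'$ using $\Fh'$ and $g'=f'^n$. These maps depend continuously on $(f',\Fh')$. The inclusions used above are inclusions of compact sets in open sets, so they persist. Hence (\ref{eq:2}) holds for $(f',\Fh')$ with the same chains. By compactness, finitely many relations (\ref{eq:3}) cover $X$, and these too hold for all nearby pairs.
\end{punkt}

\section{Real analyticity of smooth Anosov foliations}

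A {\it transverse analytic structure} for $\Fh$ is a maximal atlas of smooth local submersions to $\R^q$ which define $\Fh$ and have real analytic transition maps. It amounts to an analytic structure on every smooth transversal, compatible with the smooth structure, such that all holonomy maps are analytic.

\begin{theorem}\label{t31}
If $(f,\Fh)$ is contracting, then $\Fh$ has exactly one $f$-invariant transverse analytic structure.
\end{theorem}

The proof rests on a lemma about formal power series $P=\sum_{k\ge1}P_k$ between finite dimensional normed spaces. We regard $P_k$ as a symmetric $k$-linear map and write $\|P_k\|$ for its norm. The spaces may vary from one series to another.

\begin{lemma}\label{t32}
Let $\Hh$ be a set of such series with $\sup_{h\in\Hh}\|h_k\|<\infty$ for every $k$. Assume that there are constants $m$ and $c$ such that every $h\in\Hh$ has a factorization
\[
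h=B\circ h^{(l)}\circ\dots\circ h^{(1)}\circ A\;,\qquad l\le m\;,\quad h^{(i)}\in\Hh\;,
\]
with the following properties:\\
a) $\|A_k\|\le c^k$ and $\|B_k\|\le c^k$ for all $k$.\\
b) For $0\le i\le l$ the linear part of $G^{(i)}=h^{(i)}\circ\dots\circ h^{(1)}\circ A$ has norm at most $1/4$.\\
Then there is an $R$ with $\|h_k\|\le R^k$ for all $h\in\Hh$ and all $k$.
\end{lemma}

\begin{proof}
Let $L$ bound $1+\|P_1\|$ for all $P\in\Hh$ and all the series $B$. Put $\Lambda=(m+2)L^{m+1}$ and fix $r\ge2$ with $\Lambda2^{-r-1}\le1/2$. For $K>r$ set
\[
|P|_\rho=\sum_{k\le K}\|P_k\|\rho^k\;,\qquad |P|^+_\rho=\sum_{r<k\le K}\|P_k\|\rho^k\;.
\]
Then $|P\circ Q|_\rho\le|P|_{|Q|_\rho}$. Below, $C$ is a constant which may depend on $r$ but not on $K$. The coefficients of degree at most $r$ of all the series in the statement are bounded by such a constant.

Let $P$ be in $\Hh$ or one of the series $B$, and let $Q$ be one of the $G^{(i)}$. We claim that
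\begin{equation}\label{eq:4}
|P\circ Q|^+_\rho\le C\rho^{r+1}+L\,|Q|^+_\rho+|P|^+_{|Q|_\rho}
\end{equation}
whenever $\rho$ and $|Q|_\rho$ are smaller than a constant independent of $K$. To see this, let $\bar P,\bar Q$ be the parts of degree at most $r$ and write
\[
P\circ Q=\bar P\circ\bar Q+(\bar P\circ Q-\bar P\circ\bar Q)+(P-\bar P)\circ Q\;.
\]
The first summand is a polynomial of degree at most $r^2$ with bounded coefficients, so it contributes at most $C\rho^{r+1}$. The second contributes at most
\[
\sum_{j\le r}j\,\|P_j\|\,|Q|_\rho^{\,j-1}\,|Q|^+_\rho\le L\,|Q|_\rho^+\;.
\]
The third contributes at most the last term of (\ref{eq:4}).

By a) we may also assume that $|A|^+_\rho$ and $|B|^+_\rho$ are at most $C\rho^{r+1}$ for small $\rho$. Choose
\[
M>\max\Big(4\Lambda C,\ \sup_{h\in\Hh}\|h_{r+1}\|\Big)\;,\qquad b=2C+2^{-r-1}M\;.
\]
Then $\Lambda b\le M$. Consider the assertion
\[
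(*)_\rho\qquad\qquad |h|^+_\rho\le M\rho^{r+1}\quad\text{for all }h\in\Hh\;.
\]
We show that $(*)_{\rho/2}$ implies $(*)_\rho$ for $\rho\le\rho_0$, where $\rho_0$ does not depend on $K$.

Assume $(*)_{\rho/2}$ and factor a given $h$. Put $G^{(l+1)}=B\circ G^{(l)}=h$. We prove by induction that
\[
|G^{(i)}|^+_\rho\le(i+1)L^i\,b\,\rho^{r+1}\qquad(0\le i\le l+1)\;.
\]
This is clear for $G^{(0)}=A$. If it holds for some $i\le l$, then b) gives
\[
|G^{(i)}|_\rho\le\rho/4+C\rho^2+M\rho^{r+1}\le\rho/2
\]
for small $\rho_0$. Apply (\ref{eq:4}) with $Q=G^{(i)}$. Its last term is at most $2^{-r-1}M\rho^{r+1}$ if $P\in\Hh$, and at most $C\rho^{r+1}$ if $P=B$. Hence
\[
|G^{(i+1)}|^+_\rho\le b\rho^{r+1}+(i+1)L^{i+1}b\rho^{r+1}\le(i+2)L^{i+1}b\rho^{r+1}\;.
\]
This completes the induction. For $i=l+1$ we get $|h|^+_\rho\le\Lambda b\rho^{r+1}\le M\rho^{r+1}$, which is $(*)_\rho$.

For fixed $K$ the assertion $(*)_\rho$ is true for all sufficiently small $\rho$, because $M>\sup\|h_{r+1}\|$. By repeated doubling it is true for $\rho=\rho_0$. As $K$ was arbitrary, $\|h_k\|\le M\rho_0^{r+1-k}$ for all $k>r$.
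\end{proof}

\begin{proofof}{\ref{t31}}
We first choose coordinates in which the $F_i$ are polynomial. Distinguish one index in each cycle of the map $\sigma$. For such an index $i$ let $R_i:W_i\to W_i$ be the composition of the maps $F_j$ around the cycle. It is an embedding and a contraction, so it has a unique fixed point.

By Sternberg's theorem \cite{St}, a smooth germ of a diffeomorphism at a fixed point, all of whose eigenvalues have absolute value less than one, is smoothly conjugate to a polynomial map. So there is a smooth chart $\psi$ on a ball about the fixed point with $\psi\circ R_i=P_i\circ\psi$ for a polynomial map $P_i$. For large $a$ the map $\psi_i=\psi\circ R_i^a$ embeds all of $W_i$ in $\R^q$ and satisfies the same relation.

Every other index $j$ reaches a distinguished index under iteration of $\sigma$. We can therefore define $\psi_j=\psi_{\sigma(j)}\circ F_j$ recursively. In the coordinates $\psi_j$, each $F_j$ is either the identity or one of the $P_i$.

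Let $\Hh$ be the set of Taylor series of the maps $h_{ij}$ in these coordinates, taken at all points of $D_i$, with constant terms dropped. On the tangent space at $\psi_j(y)$ we use the image of the Euclidean norm under $D\psi_j(y)$. These norms are uniformly equivalent to the standard one, and with them the bounds of lemma \ref{t22} remain true.

Relation (\ref{eq:2}) is now a factorization as in lemma \ref{t32}. Here $A$ is a Taylor series of $F_i$, and $B$ is a Taylor series of the inverse of $F_j$. Condition a) holds because these maps are analytic and the base points range over compact sets. Condition b) is part of lemma \ref{t22}. Thus each $h_{ij}$ is analytic on $\inn D_i$ in the new coordinates. The submersions $\psi_i\circ p_i$ on $V_i$ therefore define a transverse analytic structure. By (\ref{eq:3}) it is invariant under $g$.

Next we show that two $g$-invariant structures coincide. Both induce analytic structures on the discs $\inn W_j$ for which the $F_j$ are analytic. Near the fixed point of $R_i$ choose an analytic chart for each structure. Let $u$ be the smooth change of coordinates, and let $R'$ and $R''$ be the expressions of $R_i$ in the two charts. For large $a$ we have
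\[
u=(R'')^{-a}\circ u\circ(R')^a
\]
on a small closed ball which $(R')^a$ maps into itself. On this ball $(R')^a$ and $u\circ(R')^a$ have derivatives of norm at most $1/4$. Lemma \ref{t32} with $m=1$ shows that $u$ is analytic. Every $W_j$ is carried into the interior of one of these balls by a composition of the maps $F_l$. So the two structures agree on all the discs, and hence everywhere.

Finally, the image of our structure under $f$ is again $g$-invariant. By uniqueness the structure is $f$-invariant.
\end{proofof}

\begin{remarknn}
The time one map of a flow moves points within the leaves of $\Fh^{cu}$, so it preserves every transverse analytic structure. Thus a smooth weak unstable foliation of an Anosov flow has exactly one such structure. In dimension three this is the structure underlying the projective structure of \cite{Gh2}.
\end{remarknn}

\begin{theorem}\label{t33}
Let $X$ carry a smooth Anosov diffeomorphism or a smooth Anosov flow whose stable and unstable bundles $E^s$ and $E^u$ are smooth. Then there is exactly one real analytic structure on $X$, compatible with its smooth structure, for which the dynamics, $E^s$ and $E^u$ are analytic. In particular, every smooth conjugacy between two such systems is analytic for these structures.
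\end{theorem}

\begin{proof}
1) Let $f$ be a diffeomorphism. Apply theorem \ref{t31} to $(f,\Fh^u)$ and to $(f^{-1},\Fh^s)$. Let $y$ and $z$ be local submersions from the two atlases. The pairs $(y,z)$ are charts of $X$. In these charts the transition maps and $f$ have the form $(y,z)\mapsto(A(y),A'(z))$ with $A,A'$ analytic. This proves existence. Any analytic structure as in the statement induces invariant transverse analytic structures. By theorem \ref{t31} the charts $(y,z)$ are analytic for it, which proves uniqueness.

2) Let $\phi^t$ be a flow with generator $\xi$. Both weak foliations are smooth. Let $y$ and $z$ be local submersions from the transverse analytic atlases of $\Fh^{cu}$ and $\Fh^{cs}$. The fibres of $(y,z)$ are pieces of orbits. We need a time coordinate.

Let $\alpha$ be the smooth invariant $1$-form with $\alpha(\xi)=1$ and kernel $E^s\oplus E^u$. The form $d\alpha$ is invariant and is annihilated by contraction with $\xi$. So in a flow box it is the pullback of a $2$-form in the variables $(y,z)$. We claim that this form is analytic.

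Choose finitely many flow boxes, and compact sets $K_a$ inside them whose interiors cover $X$. Let $\omega_a(y,z)$ be the vector of coefficients of $d\alpha$ in the $a$-th box. Fix a large $T$. Suppose that $x\in K_a$ has coordinates $(y_0,z_0)$ and that $\phi^Tx\in K_b$. Near $x$ the map $\phi^T$ induces an analytic map $(y,z)\mapsto(A(y),A'(z))$, and $\|DA(y_0)\|$ tends to zero uniformly as $T\to\infty$. Invariance of $d\alpha$ gives
\[
\omega_a(y,z_0)=M(y)\,\omega_b(A(y),A'(z_0))\;,
\]
with an analytic matrix $M(y)$ built from $DA(y)$ and $DA'(z_0)$.

Let $\Hh$ consist of the Taylor series at $y_0$ of the graphs $y\mapsto(y,\omega_a(y,z_0))$, for all $a$ and all $x\in K_a$. The last equation is a factorization as in lemma \ref{t32}, with $m=1$ and
\[
B(y',v)=\big(A^{-1}(y'),\,M(A^{-1}(y'))\,v\big)\;.
\]
Condition b) holds for large $T$, and a) then holds by compactness. Hence $\|D_y^k\omega_a\|\le R^kk!$ on $K_a$ for $k\ge1$. Reversing time gives the same estimate for $D_z^k\omega_a$. A smooth function whose pure derivatives $\partial_j^k$ are uniformly bounded by $R^kk!$ for all $j$ and all $k\ge1$ is real analytic \cite{Br}. This proves the claim.

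Locally write $d\alpha=d\beta$ with an analytic $1$-form $\beta$ in the variables $(y,z)$. Then $\alpha-\beta=dt$ for a smooth function $t$ with $\xi t=1$, and $(y,z,t)$ is a chart. For two such charts $d(t'-t)=\beta-\beta'$, so $t'-t$ is an analytic function of $(y,z)$. We obtain an analytic atlas in which
\[
\xi=\partial_t\;,\qquad E^u=\ker dy\cap\ker\alpha\;,\qquad E^s=\ker dz\cap\ker\alpha
\]
are analytic. In any analytic structure as in the statement, $y$ and $z$ are analytic by theorem \ref{t31}. So is $\alpha$, and hence so is $t$. This proves uniqueness.
\end{proof}

\section{Finite dimensionality of the moduli}

Let $\Sh$ be one of the following spaces, with the indicated equivalence relation:\\[0.1cm]
1) The contracting pairs on $X$. Two pairs are equivalent if a smooth diffeomorphism carries one foliation to the other.\\
2) The smooth Anosov diffeomorphisms of $X$ with smooth stable and unstable foliations. Equivalence is smooth conjugacy.\\
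3) The smooth Anosov flows on $X$ with smooth weak stable and weak unstable foliations. Equivalence is smooth orbit equivalence.\\[0.1cm]
In each case we use the $C^\infty$ topology on the map or vector field together with the tangent bundles of the foliations.

\begin{theorem}\label{t41}
Every point of $\Sh$ has a neighborhood $\Uh$ and a continuous map $J:\Uh\to\R^N$, for some finite $N$, such that any two elements of $\Uh$ with the same image under $J$ are equivalent.
\end{theorem}

In particular, by invariance of domain, $\Uh$ contains no continuous family of pairwise inequivalent systems with more than $N$ parameters.

For the proof we need a version of Sternberg's construction with parameters. We write $\|\cdot\|_k$ for the $C^k$ norm. Regard the maps $F_i$ of section 2 as one map $F$ of the disjoint union $W$ of the $W_i$. Let $W^-$ be the union of slightly smaller concentric closed balls, still containing all the sets $D_i^+$ and $h_{ij}(D_i^+)$ in its interior.

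\begin{lemma}\label{t42}
There is an integer $r$ with the following property. For $F'$ sufficiently close to $F$ there are a map $Q'$, polynomial of degree at most $r$ on each disc, and a smooth embedding $\psi':W^-\to W$ such that
\[
\psi'\circ F'=(F+Q')\circ\psi'\;.
\]
Both depend continuously on $F'$ in the $C^\infty$ topology. For $F'=F$ we have $Q'=0$ and $\psi'=\id$.
\end{lemma}

\begin{proof}
We may assume $\|DF'\|\le1/3$. The set $Z$ of periodic points of $F'$ has one point in each disc which belongs to a cycle of $\sigma$, and it depends continuously on $F'$. Choose $\Lambda>\sup\|(DF)^{-1}\|$ and $r$ with $\Lambda3^{-r-1}\le1/2$. On a disc meeting $Z$, let $Q'$ be the Taylor polynomial of order $r$ of $F'-F$ at the point of $Z$. On the other discs put $Q'=0$. Then $\tilde F=F+Q'$ agrees with $F'$ to order $r$ along $Z$.

On the union $U$ of the closed balls of a small radius $\rho$ about the points of $Z$ define
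\[
\psi_0=\id\;,\qquad\psi_{a+1}=\tilde F^{-1}\circ\psi_a\circ F'\;,
\]
using the branch of $\tilde F^{-1}$ along the cycles. The differences $u_a=\psi_a-\id$ vanish to order $r$ along $Z$. Hence $\|u_a\|_r\le C\rho\,\|D^{r+1}u_a\|_0$. For $k>r$ the chain rule gives
\[
\|D^ku_{a+1}\|_0\le\tfrac12\|D^ku_a\|_0+C_k\big(\|u_a\|_{k-1}+\|F'-\tilde F\|_k\big)\;.
\]
Here $C_k$ depends only on bounds for $\|u_a\|_{k-1}$ and for finitely many derivatives of $F'$.

Take $k=r+1$ and fix $\rho$ small. Induction on $a$ gives $\|u_a\|_{r+1}\le C\|F'-\tilde F\|_{r+1}$. In particular all $\psi_a$ are defined when $F'$ is close to $F$. Induction on $k$ then bounds the sequence $(u_a)$ in every $C^k$ norm.

The iteration contracts by the factor $\Lambda3^{-r-1}$ in the supremum norm with weight $\mathrm{dist}(\cdot,Z)^{-r-1}$. So $\psi_a$ converges uniformly, and by interpolation in $C^\infty$. The convergence is uniform for $F'$ in compact sets. Therefore the limit $\psi'$ is continuous in $F'$, and $\psi'\circ F'=\tilde F\circ\psi'$ on $U$.

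Finally fix $a$ so large that $F'^a(W)$ lies well inside $U$ for all $F'$ near $F$. Extend $\psi'$ to $W^-$ as $\tilde F^{-a}\circ\psi'\circ F'^a$, with the inverse branches given by $\sigma$. For $F'=F$ this is the identity. So for $F'$ near $F$ it is defined and is an embedding.
\end{proof}

\begin{proofof}{\ref{t41}}
1) Fix a contracting pair $(f,\Fh)$. For a nearby pair $(f',\Fh')$ use \ref{t23} and lemma \ref{t42} to define
\[
\tilde F'=F+Q'\;,\qquad\tilde h'_{ij}=\psi'\circ h'_{ij}\circ\psi'^{-1}\ \text{ on }D_i\;,\qquad\pi'_i=\psi'\circ p'_i\ \text{ on }V_i\;.
\]
These depend continuously on the pair, and they satisfy (\ref{eq:2}) on $D_i$ as well as (\ref{eq:3}). If $\Uh$ is small, the partial compositions $\tilde G'_l$ take values in $D_{i_l}$ and have derivatives of norm at most $1/3$.

Let $m$ bound the lengths of the chains. Let $L\ge1$ bound the first derivatives of the $\tilde h'_{ij}$ and of the inverses of the $\tilde F'_j$ on $\Uh$. Fix $k\ge2$ with $mL^m3^{-k}\le1/2$. Shrink $\Uh$ so that all these maps are bounded in $C^{k+1}$.

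Consider two pairs in $\Uh$ with $Q'=Q''$, and let $\Delta$ be the tuple of the differences $\tilde h'_{ij}-\tilde h''_{ij}$. Put $\Delta_l=\tilde G'_l-\tilde G''_l$, so that $\Delta_0=0$. The chain rule gives $\|\Delta_l\|_{k-1}\le C\|\Delta\|_{k-1}$ and
\[
\|D^k\Delta_l\|_0\le3^{-k}\|\Delta\|_k+L\,\|D^k\Delta_{l-1}\|_0+C\|\Delta\|_{k-1}\;.
\]
Iterate this along the chain, and then compose with the common map $(\tilde F'_j)^{-1}$. By (\ref{eq:2}) we obtain
\[
\|\Delta\|_k\le\tfrac12\|\Delta\|_k+C\|\Delta\|_{k-1}\;.
\]
Together with the interpolation inequality $\|\Delta\|_{k-1}\le\delta\|\Delta\|_k+C_\delta\|\Delta\|_0$ this gives
\begin{equation}\label{eq:5}
\|\Delta\|_1\le C_*\|\Delta\|_0\;,
\end{equation}
with $C_*$ independent of the two pairs.

Choose a finite $1/(2C_*)$-dense subset of each $D_i$. Let $J(f',\Fh')$ consist of the coefficients of $Q'$ and the values of all $\tilde h'_{ij}$ on these finite sets. Suppose that two pairs have the same $J$. Then (\ref{eq:5}) gives $\|\Delta\|_0\le\frac12\|\Delta\|_0$, so $\Delta=0$. Thus the atlases $(\pi'_i)$ and $(\pi''_i)$ have the same transition maps.

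Let $E$ be a smooth complement of $T\Fh$. For $x\in V_i^0$ the implicit function theorem gives a unique small $v\in E_x$ such that $\Phi(x)=\exp_xv$ satisfies
\begin{equation}\label{eq:6}
\pi''_i(\Phi(x))=\pi'_i(x)\;.
\end{equation}
Since the transition maps agree, $\Phi(x)$ does not depend on $i$. The map $\Phi$ is smooth and $C^1$-close to the identity. So it is a diffeomorphism, and it carries $\Fh'$ to $\Fh''$.

2) Apply 1) to $(f,\Fh^u)$ and $(f^{-1},\Fh^s)$ with the same $n$, and combine the two maps $J$. Define $\Phi$ by imposing (\ref{eq:6}) for both foliations at once. It is again a diffeomorphism close to the identity.

By (\ref{eq:3}), the maps $g'$ and $g''$ have the same expression in the unstable atlases. Hence the nearby points $\Phi g'(x)$ and $g''\Phi(x)$ lie on one unstable plaque of $f''$. The same argument for the inverses shows that they lie on one stable plaque. So $\Phi g'=g''\Phi$.

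It follows that $\Phi^{-1}f''^{-1}\Phi f'$ commutes with $g'$ and is close to the identity. Since $g'$ is expansive, with a locally uniform constant, this map is the identity. Thus $\Phi$ conjugates $f'$ to $f''$.

3) Apply 1) to both weak foliations. Take for $E$ a smooth complement of the flow direction and impose (\ref{eq:6}) for both foliations. Then $\Phi$ matches both weak foliations. It therefore matches their intersections, which are the orbits.
\end{proofof}

\begin{example}\label{t43}\rm
Geodesic flows of hyperbolic metrics on a closed surface have smooth weak foliations. The holonomy of these foliations along a closed orbit records its length. So Teichm\"uller space gives nontrivial families in case 3), and $J$ cannot be taken constant in general.

Connectedness of the plaques is essential. The inverse limit of a smooth expanding map of the circle has smooth holonomy between its one-dimensional leaves, and the inverse map contracts those leaves. But the plaques along which one slides are Cantor sets, so the proof of lemma \ref{t22} breaks down. Indeed, expanding circle maps have infinitely many independent multipliers.
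\end{example}

\section{Finiteness theorems for leafwise cohomology}

Let $\Omega^\bullet$ be the complex of smooth complex valued forms along the leaves of $\Fh$, with differential $d_\Fh$. Let $H^\bullet_\Fh(X)$ be its cohomology and $\oH^\bullet_\Fh(X)$ the maximal Hausdorff quotient.

\begin{prop}\label{t51}
Let $(f,\Fh)$ be contracting and $\lambda\in\C^*$. The generalized $\lambda$-eigenspaces of $f^*$ on $H^p_\Fh(X)$ and on $\oH^p_\Fh(X)$ are finite dimensional. The natural map between them is an isomorphism.
\end{prop}

\begin{proof}
Choose smooth vector fields $Y_1,\dots,Y_b$ which are tangent to $\Fh$ and span $T\Fh$. Let $\Phi_t$ be the time one map of $\sum t_aY_a$. For $t$ near $0$ the vectors $\partial_{t_a}\Phi_t(x)$ span $T\Fh$. Let $\chi\ge0$ be a smooth function of integral one, compactly supported in this range. Choose $n$ so large that $\Psi_t=f^n\circ\Phi_t$ contracts the normal bundle $TX/T\Fh$ at least by the factor $1/2$ for these $t$. Put
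\[
\Lh\omega=\int\chi(t)\,\Psi_t^*\omega\,dt\;.
\]
This operator commutes with $d_\Fh$. The $\Phi_t$ are isotopic to the identity along the leaves, smoothly in $t$. Hence $\Lh$ induces $(f^n)^*$ on cohomology. We claim that
\begin{equation}\label{eq:7}
\|\Lh\omega\|_r\le c_0\,2^{-r}\|\omega\|_r+C_r\|\omega\|_{r-1}
\end{equation}
for $r\ge1$, with $c_0$ independent of $r$. Here the norms are defined by a connection $\nabla$.

Up to terms with fewer than $r$ derivatives of $\omega$, the value of $\nabla^r(\Psi_t^*\omega)$ on $v_1,\dots,v_r\in T_xX$ is the pullback of $\nabla^r\omega(T\Psi_tv_1,\dots,T\Psi_tv_r)$. Write
\[
T\Psi_t\,v=w+\sum_ac_a\,\partial_{t_a}\Psi_t(x)\;,\qquad w\perp T\Fh\;,
\]
with $c_a$ smooth in $(x,t)$ and linear in $v$. Then $|w|\le|v|/2$. A term with an argument $\partial_{t_a}\Psi_t(x)$ is, up to lower order terms, the $t_a$-derivative of an expression with $r-1$ derivatives of $\omega$. Integration by parts bounds it by $C_r\|\omega\|_{r-1}$. The remaining term has only arguments $w$. It is bounded by $c_02^{-r}\|\omega\|_r$, where $c_0$ bounds the pointwise norm of $\Psi_t^*$ on leafwise forms. This proves (\ref{eq:7}).

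The inclusion $C^r\subset C^{r-1}$ is compact. By Hennion's theorem \cite{He}, (\ref{eq:7}) implies that the essential spectral radius of $\Lh$ on $C^r$ is at most $c_02^{-r}$. So for large $r$ the Riesz projector $\Pi$ of $\Lh$ at $\lambda^n$ has finite rank, possibly zero.

The resolvents for different $r$ are restrictions of one another wherever both exist, and smooth forms are dense in $C^r$. Hence the image of $\Pi$ does not depend on $r$ and consists of smooth forms. For the same reason $\Lh-\lambda^n$ has a continuous inverse on $(1-\Pi)\Omega^\bullet$. This inverse and $\Pi$ are contour integrals of the resolvent, so they commute with $d_\Fh$.

We obtain a topological direct sum of complexes
\[
\Omega^\bullet=\Pi\Omega^\bullet\oplus(1-\Pi)\Omega^\bullet\;.
\]
The first summand is finite dimensional. On the cohomology and the reduced cohomology of the second, $(f^n)^*-\lambda^n$ is invertible. So on both $H^p_\Fh(X)$ and $\oH^p_\Fh(X)$ the generalized $\lambda^n$-eigenspace of $(f^n)^*$ is $H^p(\Pi\Omega^\bullet)$. It contains the generalized $\lambda$-eigenspace of $f^*$, and the assertion follows.
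\end{proof}

\begin{cor}\label{t52}
If the weak unstable foliation $\Fh^{cu}$ of a smooth Anosov flow is smooth, then $H^\bullet_{\Fh^{cu}}(X)$ is finite dimensional and Hausdorff.
\end{cor}

\begin{proof}
The time one map is isotopic to the identity along the leaves, so it acts trivially on cohomology. Apply proposition \ref{t51} with $\lambda=1$.
\end{proof}

\begin{remarknn}
For geodesic flows of hyperbolic surfaces the first of these groups was computed by Matsumoto and Mitsumatsu \cite{MM}.
\end{remarknn}

\section{A cohomological characterization of algebraic Anosov diffeomorphisms}

Let $X=\Gamma\backslash G$ be a nilmanifold, with $G$ simply connected and nilpotent. An Anosov diffeomorphism of $X$ is called algebraic if it is induced by an automorphism of $G$. For such a map, \cite{DD} corollary 3.9 gives natural isomorphisms
\begin{equation}\label{eq:8}
\oH^\bullet_{\Fh^u}(X)\cong H^\bullet(\eg^u,\C)\;,\qquad\oH^\bullet_{\Fh^s}(X)\cong H^\bullet(\eg^s,\C)\;,
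\end{equation}
where $\eg^u$ and $\eg^s$ are the unstable and stable subalgebras.

Now let $f$ be any smooth Anosov diffeomorphism of $X$ with smooth foliations. By the theorem of Franks and Manning \cite{F}, \cite{M} there are an algebraic Anosov diffeomorphism $A$ and a homeomorphism $\Theta$ homotopic to the identity with $\Theta\circ f=A\circ\Theta$. In particular all stable and unstable leaves of $f$ are dense. From now on $\eg^u,\eg^s$ and the corresponding groups $G^u,G^s$ refer to $A$.

\begin{theorem}\label{t61}
The following are equivalent:\\
a) $f$ is smoothly conjugate to an algebraic Anosov diffeomorphism.\\
b) No eigenvalue of $A$ on $\eg^s$ is an eigenvalue of $f^*$ on $\oH^1_{\Fh^u}(X)$, and no eigenvalue of $A$ on $\eg^u$ is an eigenvalue of $f^*$ on $\oH^1_{\Fh^s}(X)$.\\
c) $\Theta$ is a smooth diffeomorphism.
\end{theorem}

\begin{proof}
Clearly c) implies a). If a) holds, then by (\ref{eq:8}) all eigenvalues on $\oH^1_{\Fh^u}(X)$ have absolute value greater than one, and all eigenvalues on $\oH^1_{\Fh^s}(X)$ have absolute value less than one. This gives b).

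Assume b) and put $\Fh=\Fh^u$. Lift $f$ and $\Theta$ to $G$ so that $\Theta$ commutes with $\Gamma$ and $\Theta f=A\Theta$. Let $G=C_0\supset C_1\supset\dots$ be the descending central series. Put $Y_j=G/C_jG^u$, and let $\eta_j:G\to Y_j$ be induced by $\Theta$. These maps are continuous, $\Gamma$-equivariant and constant on the leaves. We show by induction that they are smooth. The space $Y_0$ is a point.

The projection $Y_{j+1}\to Y_j$ is a principal bundle for the vector group
\[
V=C_j/(C_j\cap C_{j+1}G^u)\;.
\]
The action of $V$ commutes with $\Gamma$, because $C_j$ is central modulo $C_{j+1}$. The eigenvalues of $A$ on $V$ are among its eigenvalues on $\eg^s$.

Suppose that $\eta_j$ is smooth. A partition of unity on $X$ gives a smooth $\Gamma$-equivariant lift $s:G\to Y_{j+1}$ of $\eta_j$. Writing the action of $V$ additively, we have $\eta_{j+1}=s+\kappa$ with a continuous map $\kappa:X\to V$. In a local trivialization of the bundle, $\kappa$ is the sum of a smooth function and a function which is constant on plaques. Hence $\omega=d_\Fh\kappa$ is a smooth closed leafwise $1$-form with values in $V$.

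The maps $A\circ s$ and $s\circ f$ are smooth lifts of $\eta_j\circ f$ with the same equivariance. So $A\circ s=s\circ f+\varphi$ for a smooth map $\varphi:X\to V$. It follows that
\[
\kappa\circ f=A\kappa+\varphi\;,\qquad f^*[\omega]=A[\omega]\;.
\]
Thus the components of $[\omega]$ lie in the sum of the generalized eigenspaces of $f^*$ on $H^1_\Fh(X)$ for the eigenvalues of $A$ on $V$. These spaces vanish by b) and proposition \ref{t51}. Hence $\omega=d_\Fh\kappa'$ with $\kappa'$ smooth. The difference $\kappa-\kappa'$ is continuous and constant on the dense leaves, so it is constant. Therefore $\eta_{j+1}$ is smooth.

We have shown that $\eta^u:G\to G/G^u$ is smooth. Its critical set projects to a closed union of leaves in $X$. Since $\eta^u$ is surjective, Sard's theorem shows that this set is not all of $X$. As every leaf is dense, it is empty. So $\eta^u$ is a submersion, and the kernel of its derivative is $E^u$.

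The same holds for $\eta^s:G\to G/G^s$, with kernel $E^s$. Therefore $(\eta^u,\eta^s)$ is a local diffeomorphism. It is the composition of $\Theta$ with the local diffeomorphism $G\to G/G^u\times G/G^s$. This proves c).
\end{proof}

\begin{cor}\label{t62}
Let $\Sh$ be the space of smooth Anosov diffeomorphisms of a nilmanifold with smooth stable and unstable foliations, topologized as in section 4. Those which are smoothly conjugate to algebraic ones form an open and closed subset of $\Sh$. In particular (\ref{eq:8}) holds on every connected component of $\Sh$ which contains an algebraic map.
\end{cor}

\begin{proof}
By structural stability we may use the same $A$ for nearby maps, with conjugacies depending continuously on the map.

To prove openness, let $f$ satisfy a) and let $\lambda$ be an eigenvalue of $A$ on $\eg^s$. Let $\Pi$ be the projector at $\lambda^n$ from the proof of proposition \ref{t51}, for $\Fh=\Fh^u$. Since $|\lambda|<1$, (\ref{eq:8}) shows that the finite dimensional complex $\Pi\Omega^\bullet$ is exact in degree one.

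For a nearby pair $(f',\Fh')$ identify $T\Fh'$ with $T\Fh$ by orthogonal projection. Define $\Lh'$ using the corresponding vector fields. For a fixed large $r$, the operators $\Lh'$ satisfy (\ref{eq:7}) with uniform constants and are uniformly bounded on $C^{r-1}$. They converge to $\Lh$ as operators $C^r\to C^{r-1}$.

Under these hypotheses the theorem of Keller and Liverani \cite{KL} applies to a small circle about $\lambda^n$. It says that the Riesz projectors $\Pi'$ for this circle eventually have the same rank as $\Pi$, and that they converge to $\Pi$ as operators $C^r\to C^{r-1}$. Apply $\Pi'$ to a basis of $\Pi\Omega^\bullet$. In the resulting bases the matrices of $d_{\Fh'}$ converge to those of $d_\Fh$. Exactness in a given degree is an open condition on finite dimensional complexes. Hence $\lambda$ is not an eigenvalue of $f'^*$ on $\oH^1_{\Fh'}(X)$.

There are finitely many such $\lambda$, and the stable foliation is treated in the same way. So b) holds for all $f'$ near $f$.

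To prove closedness, let $f_a\to f$ with each $f_a$ satisfying a). The maps $\eta^u_a$ are smooth by theorem \ref{t61}, and they converge locally uniformly to $\eta^u$. Let $W$ be a small closed stable disc of $f$ at the fixed point $\Theta^{-1}(e)\in G$. Near its base point identify $G/G^u$ with $\eg^s$ by the exponential map, so that $A$ becomes linear.

Fix a large $n$. Let $F_a:W\to W$ be $f_a^n$ followed by projection along the unstable plaques of $f_a$. For large $a$ these maps satisfy $\|DF_a\|\le1/2$ and are bounded in every $C^k$ norm. On $W$ we have
\[
\eta^u_a=A^{-n}\circ\eta^u_a\circ F_a\;.
\]
For large $k$ this gives $\|\eta_a^u\|_k\le\frac12\|\eta_a^u\|_k+C_k\|\eta_a^u\|_{k-1}$. By interpolation $\|\eta_a^u\|_k\le C'_k\|\eta_a^u\|_0$, uniformly in $a$. So $\eta^u$ is smooth on $W$.

Every unstable leaf of $X$ meets the image of $\inn W$. Since $\eta^u$ is equivariant and constant on the leaves of a smooth foliation, it is smooth everywhere. The same holds for $\eta^s$. The last two paragraphs of the proof of theorem \ref{t61} now show that $\Theta$ is a diffeomorphism.
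\end{proof}

\end{document}
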